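\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tI}{\widetilde{I}}
\newcommand{\bv}{\bar{v}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}

\title{The growth of the stable homotopy groups of spheres at $p=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\pi_tS$ be the $2$-primary part of the $t$-th stable homotopy group of spheres. We prove that, for every $k$, the group $\pi_tS$ needs at least $(\log t)^k$ generators for all $t$ in a set of positive lower density. In particular, the average rank of the stable stems grows faster than every power of the logarithm. The elements responsible for this are modeled on the long $v_1$-towers in the cohomology of the $K(2)$-local Moore spectrum and on their analogues at higher heights. We show that, after multiplication by a fixed class, towers of this length exist in the homotopy of finite complexes with a bounded number of cells. They are constructed using Brown--Gitler spectra and detected using Real bordism.
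\end{abstract}

\tableofcontents

\section{Introduction}

This paper starts from a pattern in Beaudry's computation \cite{Bea} and asks how much of it is present in the homotopy groups of spheres. We first describe the pattern and its bearing on the size of the stable stems, and then state our results.

\subsection{Background}

All spectra are localized at $2$ and $S$ denotes the sphere spectrum. For a finitely generated $\Z_{(2)}$-module $A$, let $\rk A$ be its minimal number of generators. The rank does not increase on passing to submodules or quotients, and it is subadditive in exact sequences.

In \cite{Bea}, the algebraic duality spectral sequence is used to compute an associated graded for the cohomology of the norm one Morava stabilizer group with coefficients in the Morava module of the mod $2$ Moore spectrum. The first family of differentials is
\[
d_1(\Delta_{2^r(1+2t)})=v_1^{6\cdot 2^r}\,b_{2^{r+1}(1+4t)},
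\]
and the other families have a similar shape. For each $r$, one finds $v_1$-towers whose length and spacing are both proportional to $2^r$. Each $r$ therefore contributes the same amount to the average rank, and the average over the first $T$ degrees is of order $\log T$. The same pattern appears on the Adams--Novikov $2$-line \cite{MRW,Shi}. Its source is the Frobenius: if $v_2$ is invariant modulo $(2,v_1)$, then $v_2^{2^r}$ is invariant modulo $(2,v_1^{2^r})$. At height $n$, the same reasoning gives an average of order $(\log T)^{n-1}$ in the corresponding $E_2$-terms.

It is much harder to find such towers in homotopy. The periodicity theorem of Hopkins and Smith \cite{HS} provides a $v_n$-self map on every generalized Moore spectrum of type $n$, but it does not bound the period. Oka \cite{Oka}, working at odd primes, obtained bounds from a Leibniz rule, which doubles the length of a tower each time a self map is raised to a fixed power. The spacing of the resulting towers grows faster than their length, so together they contribute only a bounded amount to the average.

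Accordingly, little is known about the size of the stable stems from below. Burklund and Senger proved that $\rk\pi_tS\leq\exp(O(\log^3t))$, and Burklund conjectured that this is the true rate of growth \cite{BurBig}. The best lower bounds of which we are aware are of order $\log\log t$. They come from Oka's families and, on average, from the failure of the telescope conjecture. See the discussions in \cite{BurBig} and \cite{BHLS}.

\subsection{Statement of Results}

Our main result shows that the growth suggested by the $E_2$-terms, at all heights together, does occur in homotopy.

\begin{thm}\label{thm:main}
For every $k\geq 1$, there is a constant $c>0$ with the following property. For all sufficiently large $T$, at least $cT$ of the integers $1\leq t\leq T$ satisfy
\[
\rk\pi_tS\geq(\log T)^k .
\]
\end{thm}

\begin{cor}\label{cor:main}
For every $k$,
\[
\lim_{T\to\infty}\frac{1}{T(\log T)^k}\sum_{t=1}^{T}\rk\pi_tS=\infty .
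\]
The order of $\pi_tS$ is not bounded by any polynomial in $t$. Further, Theorem \ref{thm:main} holds with $\pi_tS$ replaced by the $2$-primary part of the group $\Theta_t$ of homotopy $t$-spheres.
\end{cor}

The first two claims are immediate. The last follows from \cite{KM}: a quotient of $\Theta_t$ has index at most $2$ in the cokernel of $J$, and the image of $J$ is cyclic.

The classes are produced by the following result. For a ring spectrum $V$, let $I$ be the fiber of the unit $S\to V$ and let $S/I^l$ be the cofiber of $I^{\wedge l}\to S$, so that $S/I=V$. Let $\sigma$ be the generator of the stable homotopy group $\pi_1\RP^\infty\cong\Z/2$.

\begin{thm}\label{thm:lift}
Let $V$ be a finite $E_2$-ring spectrum and let $u\in\pi_*V$ have even degree.
\begin{enumerate}[(a)]
\item Let $R=S/2^a$, where $a\geq 6$ is even. If $u$ lifts to $\pi_*(S/I^3)$, then for all $t\geq0$, the image of $u^{2^{at}}$ in $\pi_*(R\wedge V)$ lifts to $\pi_*(R\wedge S/I^{2^t+2})$.
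\item If $u$ lifts to $\pi_*(S/I^2)$ and $N\geq2$ is a power of two, then $u^N\wedge\sigma\in\pi_*(V\wedge\RP^\infty)$ lifts to $\pi_*(S/I^{N+1}\wedge\RP^\infty)$.
\end{enumerate}
\end{thm}

Part (a) is a form of Oka's doubling. It gives Moore spectra whose periods are polynomial in their size. Part (b) is the main point: after multiplication by $\sigma$, the powers of $u$ lift at the linear rate predicted by the Frobenius. Its proof adapts Mahowald's construction of the elements $\eta_j$ \cite{Mah}; see also Hunter and Kuhn \cite{HuKu}.

To prove Theorem \ref{thm:main}, we apply (b) at $k$ consecutive heights and multiply the resulting classes. Two problems then arise. First, $\RP^\infty$ has infinitely many cells, so it must be mapped to a finite complex in a way that remembers $\sigma$. Second, the product has a factor $\sigma^{\wedge k}$ and must be shown to be non-zero. Both are solved using Real bordism, which carries $\sigma$ to the Euler class of the sign representation.

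\begin{rem}
We do not prove that $u^N$ itself lifts at a linear rate. The constant $c$ depends on the periodicity theorem and we do not estimate it. Our detection argument uses complex conjugation, and we make no claim at odd primes.
\end{rem}

\subsection{Organization of the paper}

In Section \ref{sec:ideals}, we introduce the length of a spectrum with respect to $V$ and a tool for constructing maps to $S/I^l$. In Section \ref{sec:lift}, we prove Theorem \ref{thm:lift}. Section \ref{sec:real} contains what we need from Real bordism and fixes the ring spectra used afterwards. In Section \ref{sec:towers}, we construct the Moore spectra and the towers in their homotopy groups. In Section \ref{sec:count}, we show that products of these classes are linearly independent and count them.

\section{The powers of an ideal}\label{sec:ideals}

In this section, $V$ is a finite $E_2$-ring spectrum. We write $I^l=I^{\wedge l}$ and $\varepsilon^l:I^l\to S$ for the canonical map.

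\subsection{Length}

\begin{defn}
The \emph{$V$-length} of a spectrum $X$ is the least $l$ for which $\varepsilon^l\wedge X$ is null.
\end{defn}

The spectrum $V$ has length at most $1$. The length does not increase on passing to retracts or on smashing with another spectrum, and the length of a finite wedge is the maximum of the lengths of its summands. If $X$ has length at most $l$, then $X\to S/I^l\wedge X$ has a retraction.

\begin{lem}\label{lem:length}
\begin{enumerate}[(a)]
\item In a cofiber sequence $X\to Y\to Z$, the length of $Y$ is at most the sum of the lengths of $X$ and $Z$.
\item Let $f:S\to X$ satisfy $f\varepsilon^l=0$ and let $z\in\pi_*(V\wedge Y)$ lift to $\pi_*(S/I^{l+1}\wedge Y)$. Then $f\wedge z\in\pi_*(X\wedge V\wedge Y)$ is in the image of $\pi_*(X\wedge Y)$.
\end{enumerate}
\end{lem}
\begin{proof}
If $\varepsilon^{l'}\wedge Z=0$, then $\varepsilon^{l'}\wedge Y$ factors through $X$. If also $\varepsilon^l\wedge X=0$, precomposing with $\varepsilon^l$ gives zero. This proves (a). In (b), the boundary of $z$ in $\pi_{*-1}(I\wedge Y)$ lifts to $I^l\wedge I\wedge Y$. Therefore, the boundary of $f\wedge z$ factors through $f\varepsilon^l$ and is zero.
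\end{proof}

\subsection{A deformation of the category of spectra}

The next construction is due to Burklund \cite[Section 4]{BurMoore}, following Pstr\k{a}gowski \cite{Pst}. We recall it since it is short. Call a cofiber sequence $X\to Y\to Z$ of finite spectra \emph{$V$-split} if $V\wedge X\to V\wedge Y$ has a retraction.

\begin{prop}\label{prop:def}
There is a presentably symmetric monoidal stable $\infty$-category $\cD$, a symmetric monoidal functor $\nu$ from finite spectra to $\cD$, and a symmetric monoidal, colimit preserving functor from $\cD$ to spectra, called realization, such that:
\begin{enumerate}[(a)]
\item the realization of $\nu X$ is $X$,
\item $\nu$ takes $V$-split cofiber sequences to cofiber sequences,
\item $[\Sigma^{-s}\nu X,\nu(V\wedge W)]=0$ for all finite $X$ and $W$ and all $s>0$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider the additive presheaves of spectra on finite spectra, with the Day convolution, and let $\nu X=\tau_{\geq0}F(-,X)$. Let $\cD$ be the stable localization which inverts the maps $\nu Y/\nu X\to\nu Z$ for the $V$-split sequences. These maps are closed under tensoring with representables, so the localization is symmetric monoidal. They are inverted by the colimit preserving extension of $\nu X\mapsto X$, which gives (a) and (b). For a $V$-split sequence, every map $X\to V\wedge W$ extends over $Y$. Hence, the presheaf $\nu(V\wedge W)$ is already local. Its values are connective, which gives (c).
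\end{proof}

The sequence $S\to V\to\Sigma I$ is $V$-split, so $\tI=\Sigma^{-1}\nu(\Sigma I)$ is the fiber of $\one\to\nu V$. Let $A_l$ be the cofiber of $\tI^{\otimes l}\to\one$. It realizes to $S/I^l$.

Say that an object of $\cD$ has \emph{depth at least $r$} if it is obtained by finitely many extensions from objects $\Sigma^{-s}\nu X$ with $s\geq r$. These lower bounds add under tensor products and drop by one under suspension. The object $\tI$ has depth at least $1$.

\begin{lem}\label{lem:depth}
Let $\one\to Q$ be a map in $\cD$ whose fiber has depth at least $r$. The space of maps $Q\to A_l$ under $\one$ is non-empty if $r\geq l$, connected if $r\geq l+1$, and simply connected if $r\geq l+2$.
\end{lem}
\begin{proof}
The object $A_l$ has a filtration with layers $\Sigma^{-s}\nu(V\wedge(\Sigma I)^{\wedge s})$ for $0\leq s<l$. By Proposition \ref{prop:def}(c), $[Z,A_l]=0$ whenever $Z$ has depth at least $l$. If $Z$ is the fiber of $\one\to Q$, the space in question is the space of null-homotopies of $Z\to A_l$. When it is non-empty, its $i$-th homotopy group is $[\Sigma^{i+1}Z,A_l]$.
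\end{proof}

\section{Lifting powers}\label{sec:lift}

The goal of this section is to prove Theorem \ref{thm:lift}. Here and later, we use the following result of Burklund \cite[Theorem 1.5 and Section 5]{BurMoore}.

\begin{thm}[Burklund]\label{thm:burklund}
Let $A$ be an $E_{r+1}$-ring spectrum with $r\geq2$ and let $x\in\pi_*A$ have even degree. For every even $q\geq2r+2$, the cofiber $A/x^q$ admits the structure of an $E_r$-algebra over $A$.
\end{thm}

\subsection{The polynomial rate}

\begin{proof}[Proof of Theorem \ref{thm:lift}(a)]
By Theorem \ref{thm:burklund}, $R$ is homotopy commutative and associative. Let $P=2^a$. It suffices to show that, if $l\geq3$ and $x\in\pi_*(R\wedge S/I^l)$ has even degree and image $\bar x$ in $\pi_*(R\wedge V)$, then $\bar x^P$ lifts to $\pi_*(R\wedge S/I^{2l-2})$.

Regard $\tI^{\otimes l}\to\one$ as a two step filtration of $\one$ and let $\Fil^\bullet$ be its $P$-th tensor power. The layer $\gr^r$ is a sum of tensor products of $r$ copies of $\tI^{\otimes l}$ and $P-r$ copies of $A_l$. Since $A_l$ has depth at least $0$, the object $\Fil^r$ has depth at least $rl$. Let $Q_r=\one/\Fil^r$. There is a $\Sigma_P$-equivariant cofiber sequence
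\[
\gr^1\to Q_2\to Q_1=A_l^{\otimes P},
\]
in which $\gr^1$ is a sum of $P$ objects which are permuted transitively.

By Lemma \ref{lem:depth}, the spaces of maps $Q_2\to A_{2l-2}$, $Q_2\to A_{l-2}$ and $Q_1\to A_{l-2}$ under $\one$ are simply connected. So the space of maps of arrows under $\one$
\[
\varphi:(Q_2\to Q_1)\longrightarrow(A_{2l-2}\to A_{l-2})
\]
is non-empty and connected. In particular, $\varphi$ is unchanged up to homotopy by every permutation. The same holds for the induced map $\gr^1\to G$, where $G$ is the fiber of $A_{2l-2}\to A_{l-2}$.

Now realize, keeping the same notation. Let $\xi\in\pi_*(R\wedge Q_1)$ be obtained from $x^{\wedge P}$ by multiplying the copies of $R$. It is invariant under $\Sigma_P$. Therefore, the $P$ components of its boundary in $\pi_*(R\wedge\gr^1)$ have the same image in $\pi_*(R\wedge G)$. This group is killed by $P$, so $\varphi(\xi)$ lifts to $\pi_*(R\wedge S/I^{2l-2})$.

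Finally, Lemma \ref{lem:depth} shows that there is only one map $Q_1\to A_1=\nu V$ under $\one$. So the composite $Q_1\to A_{l-2}\to\nu V$ is given by the multiplication of $V$, and the image of $\varphi(\xi)$ in $\pi_*(R\wedge V)$ is $\bar x^P$.
\end{proof}

\subsection{The linear rate}

Let $N\geq2$ be a power of two, let $C_N$ be the space of ordered configurations of $N$ points in the plane, and let
\[
DX=(C_N)_+\wedge_{\Sigma_N}X^{\wedge N}.
\]
We use the following facts.
\begin{enumerate}[(1)]
\item The space $C_N/\Sigma_N$ is equivalent to a connected finite complex of dimension $N-1$. For $d$ even, $DS^{d-1}\simeq\Sigma^{N(d-2)}DS^1$ \cite{CMM}.
\item For $d$ even, the mod $2$ homology of $\Sigma DS^{d-1}$ in its top degree $Nd$ is one dimensional, and the canonical map $\Sigma DS^{d-1}\to DS^d$ is non-zero on it. Indeed, the iterated operation $Q_1\cdots Q_1$ suspends to the $N$-th power \cite[Chapter III]{CLM}.
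\item The spectrum $B=\Sigma^{-N}DS^1$ is the Brown--Gitler spectrum $B(N/2)$ \cite{BP}. Hence, for every space $X$, the map $B_N(X)\to H_N(X;\F_2)$ induced by the generator $\iota\in H^0(B;\F_2)$ is surjective \cite{BG}.
\end{enumerate}

The next lemma is the key step in Mahowald's construction \cite{Mah}.

\begin{lem}\label{lem:mahowald}
There is a map $g:S^N\to B\wedge\RP^\infty$ such that $(e\wedge\RP^\infty)\circ g=\sigma$ for every map $e:B\to S^{N-1}$ which is non-zero in mod $2$ cohomology.
\end{lem}
\begin{proof}
Let $x$ generate $H^1(\RP^\infty;\F_2)$. By (3), there is a map $g$ with $g^*(\iota\otimes x^N)\neq0$. Let $b=Sq^{N/2}\cdots Sq^2Sq^1$, so that $bx=x^N$. Since $g^*$ vanishes on the image of the Steenrod operations of positive degree,
\[
g^*(\chi(b)\iota\otimes x)=g^*(\iota\otimes bx)\neq0.
\]
Thus $\chi(b)\iota$ is the non-zero class in $H^{N-1}(B;\F_2)$, and $(e\wedge\RP^\infty)\circ g$ is non-zero in cohomology.
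\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lift}(b)]
Let $d$ be the degree of $u$. A lift of $u$ to $S/I^2$ is the same as a map of arrows $(S^{d-1}\to0)\to(I^2\to S)$. Apply $D$, compose with the multiplication $DS\to S$, and take cofibers. This gives a map
\[
\Sigma DS^{d-1}\longrightarrow S/D(I^2).
\]
By (1), the object $D(\tI^{\otimes2})$ of $\cD$ is built from the objects $\Sigma^e\tI^{\otimes2N}$ with $0\leq e\leq N-1$. So it has depth at least $N+1$. (Estimates of this kind for extended powers go back to Bruner \cite{BMMS}.) By Lemma \ref{lem:depth}, there is a map $\one/D(\tI^{\otimes2})\to A_{N+1}$ under $\one$. Realizing and composing, we obtain
\[
\psi:\Sigma DS^{d-1}\longrightarrow S/I^{N+1}.
\]

We identify the composite of $\psi$ with the projection to $V$. The $E_2$-structure of $\nu V$ provides a null-homotopy of $D(\tI^{\otimes2})\to\one\to\nu V$. By Lemma \ref{lem:depth}, it is the only one. So the composite is
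\[
\Sigma DS^{d-1}\longrightarrow DS^d\xrightarrow{Du}DV\longrightarrow V.
\]
The source has dimension $Nd$, and $DS^d$ has a single bottom cell, in dimension $Nd$, on which the remaining map is $u^N$. Therefore, the composite is $u^N\circ e$ for a map $e:\Sigma DS^{d-1}\to S^{Nd}$. By (2), $e$ is non-zero in mod $2$ cohomology. By (1), $\Sigma DS^{d-1}$ is a suspension of $B$. Lemma \ref{lem:mahowald} shows that $(\psi\wedge\RP^\infty)\circ g$ is the desired lift.
\end{proof}

\section{Real bordism}\label{sec:real}

In this section, we set up the theory which will detect our classes. For the rest of the paper, we fix $k\geq1$ and let
\[
m=k+1,\qquad n=m+k+1.
\]

\subsection{Local systems on $\RP^k$}\label{sub:local}

A spectrum with an action of the group of order two determines a local system of spectra on $\RP^k$. For a local system $X$, we write $\pi_*X$ for the homotopy groups of its stalk and $\Gamma X$ for its spectrum of sections. The skeleta of $\RP^k$ give a filtration of $\pi_*\Gamma X$ and a spectral sequence
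\[
H^s(\RP^k;\pi_tX)\Longrightarrow\pi_{t-s}\Gamma X,
\]
both of which are compatible with products. Let $\alpha$ generate $H^1(\RP^k;\F_2)$.

Let $\M$ be the local system of $E_\infty$-rings given by Real bordism and let $\rho$ be the regular representation. We use the following facts, for which see \cite{HK} and \cite[Section 5]{HHR}. Choose polynomial generators $x_l\in MU_{2l}$ such that $v_i=x_{2^i-1}$ is the coefficient of $x^{2^i}$ in the $2$-series, and let $v_0=2$. Each $x_l$ underlies a map $\bar x_l:S^{l\rho}\to\M$, and the monodromy on $MU_{2l}$ is $(-1)^l$. The Real orientation restricts, on the fixed points of $\mathbb{C}P^\infty$, to a map of local systems
\[
\bar x:\RP^\infty\to S^\rho\wedge\M.
\]
Its restriction to $\RP^1$ is the inclusion of the fixed points $S^1\to S^\rho$, followed by the unit. We call this class $\bar a\in\pi_1\Gamma(S^\rho\wedge\M)$. It is detected by the Euler class of the sign representation, which reduces to $\alpha$ modulo $2$.

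The vector bundle on $\RP^k$ associated to $2^k\rho$ is trivial, so we may regard $\bv_i^{\,2^k}$ as an element of $\pi_*\Gamma\M$. Call a positive integer \emph{admissible} if it is divisible by $2^{k+3}$. For admissible $j_0,\dots,j_i$, let
\[
K(j_0,\dots,j_i)=\M/\bv_0^{\,j_0}\wedge_\M\cdots\wedge_\M\M/\bv_i^{\,j_i}.
\]
Its stalk has homotopy groups $MU_*/(v_0^{j_0},\dots,v_i^{j_i})$. By Theorem \ref{thm:burklund} applied to $\Gamma\M$, each factor has a unital $\M$-linear multiplication, and hence so does $K(j_0,\dots,j_i)$. There are evident unital maps between these modules which lower the exponents or add further factors.

\begin{defn}\label{defn:symbol}
Let $K=K(j_0,\dots,j_i)$ and let $\omega\in\pi_*\Gamma(S^\rho\wedge K)$ have odd degree. Since $\pi_*K$ is even, $\omega$ has filtration at least $1$ and determines a class in $H^1(\RP^k;\pi_*(S^\rho\wedge K))$. Its reduction modulo $2$ has the form $\alpha f$ for a unique $f\in\pi_*K/2$. We call $f$ the \emph{symbol} of $\omega$.
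\end{defn}

For example, the symbol of $\bar a$ is $1$. Symbols are natural for maps between such modules.

\begin{lem}\label{lem:detect}
Let $K=K(j_0,\dots,j_{n-1})$ and
\[
H=MU_*/(2,x_1,\dots,x_k,v_1,\dots,v_{m-1},v_m^{j_m},\dots,v_{n-1}^{j_{n-1}}).
\]
There is a homomorphism from the subgroup of elements of filtration $k$ in $\pi_*\Gamma(S^{k\rho}\wedge K)$ to $H$ which takes any product of $k$ classes of odd degree in $\pi_*\Gamma(S^\rho\wedge K)$ to the product of their symbols.
\end{lem}
\begin{proof}
Let $Q$ be the quotient of $\M$ by the regular sequence which defines $H$, with repetitions omitted. Note that $v_m$ is not among $x_1,\dots,x_k$. There is a unital map $K\to Q$, and $\pi_*Q=H$ has trivial monodromy.

We claim that the spectral sequence for $S^{l\rho}\wedge Q$ collapses for every $l\in\Z$. Since $\pi_tQ=0$ for $0<t\leq2k+1$, the classes in $H^*(\RP^k;\pi_0Q)$ are permanent cycles for every $l$. Any other class is a sum of products of such a class, for some other value of $l$, with a monomial in the $\bar x_i$. This proves the claim. Therefore, the elements of filtration $k$ in $\pi_*\Gamma(S^{k\rho}\wedge Q)$ form the group $H^k(\RP^k;H)=\alpha^kH$. The result follows from the compatibility of the spectral sequence with products.
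\end{proof}

\subsection{Replacing $\RP^\infty$ by a finite complex}

\begin{prop}\label{prop:theta}
Let $K=K(e_0,\dots,e_{m-1})$. There are a finite spectrum $F$, a map $\lambda:\RP^\infty\to F$, an admissible integer $c_0$ and a map of local systems
\[
w:\Sigma^{c_0|v_m|}F\to S^\rho\wedge K
\]
such that the class $\theta=\lambda\sigma\in\pi_1F$ satisfies $w\theta=\bv_m^{\,c_0}\bar a$.
\end{prop}
\begin{proof}
Let $L=\bv_m^{-1}K$. The ideal $(v_0,\dots,v_{m-1})$ is nilpotent in $\pi_*L$ and $v_m$ is a unit, so the $2$-series is invertible in $\pi_*L((x))$. As in \cite{GS}, it follows that the Tate spectrum of the stalk of $L$, for the trivial action of $\Z/2$, is zero. So the norm map
\[
L\wedge\RP^\infty_+\longrightarrow F(\RP^\infty_+,L)
\]
is an equivalence of local systems. This map is induced by the norm map of the sphere, which is adjoint to a pairing $\RP^\infty_+\wedge\RP^\infty_+\to S$.

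In particular, $\bar x$ is the norm of a section of $S^\rho\wedge L\wedge\RP^\infty_+$. The functor $\Gamma$ commutes with filtered colimits. So, for some $d$ and $c_0$, the class $\bv_m^{\,c_0}\bar x$ is the norm of the image of a section $w$ of $S^\rho\wedge K\wedge\RP^d_+$. Let $F$ be the Spanier--Whitehead dual of $\RP^d_+$ and let $\lambda$ be induced by the pairing. Regard $w$ as a map out of $F$. Then $w\lambda=\bv_m^{\,c_0}\bar x$ with values in $S^\rho\wedge L$. Restricting to $\RP^1$ gives $w\theta=\bv_m^{\,c_0}\bar a$ after inverting $\bv_m$. This identity holds before inverting $\bv_m$ once $w$ is multiplied by a further power of $\bv_m$.
\end{proof}

\subsection{The ring spectra $V_i$}\label{sub:rings}

We will use the following consequence of the binomial theorem.

\begin{lem}\label{lem:binomial}
Let $y$ and $z$ be commuting elements of a ring in which $2^a=0$. If $(y-z)^\ell=0$ and $2^t\geq2^a\ell$, then $y^{2^t}=z^{2^t}$.
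\end{lem}
\begin{proof}
The coefficients $\binom{2^t}{b}$ with $0<b<\ell$ are divisible by $2^a$.
\end{proof}

\begin{prop}\label{prop:rings}
There are admissible integers $e_0,\dots,e_n$, finite $E_2$-ring spectra $V_0,\dots,V_n$ and classes $u_i\in\pi_*V_{i-1}$ for $1\leq i\leq n$ such that:
\begin{enumerate}[(a)]
\item $V_0=S/2^{e_0}$ and $V_i=V_{i-1}/u_i$,
\item the image of $u_i$ in $\pi_*\Gamma(\M\wedge V_{i-1})$ is $\bv_i^{\,e_i}$, so that $\M\wedge V_i\simeq K(e_0,\dots,e_i)$,
\item every power of $u_i$ lifts to $S/I_{i-1}^3$, where $I_{i-1}$ is the fiber of $S\to V_{i-1}$.
\end{enumerate}
Once $V_{i-1}$ is chosen, $e_i$ can be taken to be arbitrarily large.
\end{prop}
\begin{proof}
We construct $V_i$ as an $E_{n+2-i}$-ring spectrum. For $V_0$, apply Theorem \ref{thm:burklund} with $e_0$ large. Suppose that $V_{i-1}$ is given. By \cite{HS}, there is a $v_i$-element $u\in\pi_*V_{i-1}$, which we may assume has even degree. By the asymptotic naturality of $v_i$-self maps \cite{HS}, after replacing $u$ by a power, multiplication by $u$ is covered by a self map of $S/I_{i-1}^3$. This gives (c) for all powers of $u$.

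The Hurewicz image of $u$ in $MU_*V_{i-1}$ is primitive and not nilpotent. By \cite{Lan}, it is congruent to a power of $v_i$ modulo the nilpotent ideal $(v_0,\dots,v_{i-1})$. After raising $u$ to an admissible power, $u-\bv_i^{\,e}$ is therefore defined in $\pi_*\Gamma(\M\wedge V_{i-1})$ for some admissible $e$, and is nilpotent on the stalk. Since $\RP^k$ is finite, it is nilpotent. By Lemma \ref{lem:binomial}, a power of $u$ satisfies (b). Let $u_i$ be a large even power of this class and apply Theorem \ref{thm:burklund}.
\end{proof}

We now make our choices, in the following order. First, choose $V_0,\dots,V_{m-1}$. Next, apply Proposition \ref{prop:theta} to $K(e_0,\dots,e_{m-1})$ to get $F$, $\theta$, $w$ and $c_0$. Finally, choose $V_m,\dots,V_n$, with
\begin{equation}\label{eqn:em}
e_m>kc_0 .
\end{equation}
Let $a=2^ke_0$. Then $2^a$ is null on every spectrum which is built from at most $2^k$ suspensions of $V_m$. From now on, a \emph{constant} is a number which depends only on these choices.

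\section{Long towers in finite complexes}\label{sec:towers}

In this section, we construct large Moore spectra with a fixed number of cells and produce towers in their homotopy groups.

\subsection{Self maps of polynomial period}

Let $m<i<n$. Let $M$ be a finite spectrum on which $2^a$ is null and whose $V_{i-1}$-length is at most $\ell$, where $\ell\geq2$.

\begin{prop}\label{prop:selfmap}
There is a constant $\beta$ such that, for all such $M$, there are an integer $1\leq P\leq\ell^\beta$ and a self map $y:\Sigma^{P|u_i|}M\to M$ satisfying:
\begin{enumerate}[(a)]
\item $y\wedge V_{i-1}\simeq M\wedge u_i^P$,
\item $\M\wedge y\simeq\bv_i^{\,e_iP}$ as self maps of the $\M$-module $\M\wedge M$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $V=V_{i-1}$, $I=I_{i-1}$, $R=S/2^a$ and $E=\End(M)$. Let $t=\lceil\log_2\ell\rceil$ and $P_0=2^{at}$. By Theorem \ref{thm:lift}(a), $u_i^{P_0}$ lifts to $R\wedge S/I^{\ell+1}$. The unit of $E$ is killed by $\varepsilon^\ell$. So Lemma \ref{lem:length}(b) gives a class in $\pi_*(E\wedge R)$ whose image in $\pi_*(E\wedge R\wedge V)$ is $1\wedge1\wedge u_i^{P_0}$. Since $2^a$ is null on $E$, there is a retraction $E\wedge R\to E$. Applying it, we obtain $y_0\in\pi_*E$ whose image in $\pi_*(E\wedge V)$ is $1\wedge u_i^{P_0}$.

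By Proposition \ref{prop:rings}(b), the element $y_0-\bv_i^{\,e_iP_0}$ of $\pi_*\Gamma(\M\wedge E)$ maps to zero in $\pi_*\Gamma(\M\wedge E\wedge V)$. So it lifts to $\M\wedge E\wedge I$, and its $\ell$-th power factors through $E\wedge\varepsilon^\ell=0$. The class $\bv_i^{\,e_i}$ is central. By Lemma \ref{lem:binomial}, the self map $y=y_0^{2^{a+t}}$ has both properties, with $P=2^{at+a+t}$.
\end{proof}

In the next result, part (a) allows us to iterate the construction. Part (b) is a sharper estimate, and is what makes Theorem \ref{thm:lift}(b) applicable at the linear rate.

\begin{prop}\label{prop:length}
Let $y$ and $P$ be as in Proposition \ref{prop:selfmap} and let $q\geq1$.
\begin{enumerate}[(a)]
\item The $V_i$-length of $M/y^q$ is at most $2\ell Pq$.
\item The map $M\to M/y^q$ factors through a spectrum of $V_i$-length at most $P(q+2\ell)$.
\end{enumerate}
\end{prop}
\begin{proof}
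Write $V=V_{i-1}$ and $I=I_{i-1}$. The spectrum $V\wedge M/y^q\simeq M\wedge V/u_i^{Pq}$ is built from $Pq$ suspensions of $M\wedge V_i$, so its $V_i$-length is at most $Pq$. The $V$-length of $M/y^q$ is at most $2\ell$, so $M/y^q$ is a retract of $S/I^{2\ell}\wedge M/y^q$. The latter has a filtration with $2\ell$ layers $I^b\wedge V\wedge M/y^q$. This proves (a).

For (b), consider the filtered spectra $X_b=I^b$ and $Y_b=\Sigma^{b|y|}M$, for $b\geq0$, with transition maps given by $\varepsilon$ and $y$. Let $Z_\bullet$ be their convolution. Then $Z_0=M$, and each $Z_t/Z_{t+1}$ is a finite wedge of suspensions of spectra $I^b\wedge V\wedge M/y$. So $Z_0/Z_t$ has $V_i$-length at most $tP$.

The quotients $X_\bullet/X_{2\ell}$ and $Y_\bullet/Y_q$ are filtered spectra which vanish in filtrations at least $2\ell$ and at least $q$ respectively. So their convolution vanishes in filtration $q+2\ell$. It follows that $M\to S/I^{2\ell}\wedge M/y^q$ factors through $Z_0/Z_{q+2\ell}$. Now compose with the retraction onto $M/y^q$.
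\end{proof}

\subsection{The Moore spectra}\label{sub:moore}

Let $h\geq1$ be an integer, which will tend to infinity. We define spectra $M_i$ under $S$ for $m\leq i<n$, together with upper bounds $\ell_i$ for their $V_i$-lengths. Let $M_m=V_m$ and $\ell_m=2$, and let $j_l=e_l$ for $l\leq m$.

Given $M_{i-1}$, let $y_i$ and $P_i$ be obtained from Proposition \ref{prop:selfmap} with $\ell=\ell_{i-1}$. For $1\leq r\leq h$, let
\[
M_i(r)=M_{i-1}/y_i^{2^r\ell_{i-1}},\qquad s_i(r)=2^r\ell_{i-1}e_iP_i .
\]
Finally, let
\[
M_i=M_i(h),\qquad j_i=s_i(h),\qquad\ell_i=2\ell_{i-1}j_i .
\]
By Proposition \ref{prop:length}(a), the $V_i$-length of $M_i$ is at most $\ell_i$. The spectrum $M_i$ is built from $2^{i-m}\leq2^k$ suspensions of $V_m$, so $2^a$ is null on it and the induction continues. We record three properties.

\begin{enumerate}[(1)]
\item The spectrum $M_i$ has $2^{i+1}$ cells, whose dimensions lie between $0$ and a constant multiple of $j_i$.
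\item We have $s_i(r)\geq j_{i-1}$ for $i>m+1$. Since $P_i\leq\ell_{i-1}^\beta$, there is a constant $\gamma$ such that $j_{n-1}\leq2^{\gamma h}$.
\item A choice of homotopy in Proposition \ref{prop:selfmap}(b) gives unital equivalences
\[
\M\wedge M_i(r)\simeq K(j_0,\dots,j_{i-1},s_i(r)).
\]
Under these, the canonical map $\Sigma^{(j_i-s_i(r))|v_i|}M_i(r)\to M_i$ is induced by the corresponding map on the last factor. On the homotopy groups of the stalks, it is multiplication by $v_i^{j_i-s_i(r)}$.
\end{enumerate}

For $M=M_i(r)$ and $\kappa\in\pi_*(M\wedge F)$ of odd degree, apply $w$ to get a section of
\[
S^\rho\wedge K(e_0,\dots,e_{m-1})\wedge M\simeq S^\rho\wedge K(e_0,\dots,e_{m-1})\wedge_\M K(j_0,\dots,j_{i-1},s_i(r)).
\]
Multiplying the first $m$ factors of the two modules gives a section $\omega(\kappa)$ of $S^\rho\wedge K(j_0,\dots,j_{i-1},s_i(r))$, of odd degree. We call its symbol the symbol of $\kappa$. This construction is compatible with the maps in (3).

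\subsection{The towers}

For $m<i<n$ and $1\leq r\leq h$, let $2^{t}$ be the least power of two such that $2^t\geq2n\,s_i(r)$, and put $\mu_i(r)=2^te_{i+1}$. Then
\begin{equation}\label{eqn:mu}
2n\,s_i(r)\leq\mu_i(r)\leq4ne_{i+1}\,s_i(r).
\end{equation}

\begin{thm}\label{thm:towers}
Let $N\geq0$ be a multiple of $\mu_i(r)$ and write $s=s_i(r)$. There is a class
\[
\kappa_i(r,N)\in\pi_*(M_i\wedge F)
\]
of degree $(j_i-s)|v_i|+N|v_{i+1}|+1$ whose symbol has the form $v_i^{j_i-s}f$, where
\[
f\equiv v_m^{c_0}v_{i+1}^N\mod(2,v_1^{e_1},\dots,v_i^{e_i}).
\]
\end{thm}
\begin{proof}
Write $N=2^te_{i+1}b$, with $t$ as above, and let $z=u_{i+1}^{2^tb}\in\pi_*V_i$. By Proposition \ref{prop:rings}(c), Theorem \ref{thm:lift}(b) applies to $u_{i+1}^b$. Composing with $\lambda$, we find that $z\wedge\theta\in\pi_*(V_i\wedge F)$ lifts to $S/I_i^{2^t+1}\wedge F$.

Let $\iota:S\to M_i(r)$ be the inclusion of the bottom cell. By Proposition \ref{prop:length}(b), it factors through a spectrum of $V_i$-length at most
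\[
P_i(2^r\ell_{i-1}+2\ell_{i-1})\leq2s\leq2^t.
\]
So $\iota$ vanishes on $I_i^{2^t}$. By Lemma \ref{lem:length}(b), there is a class $\kappa\in\pi_*(M_i(r)\wedge F)$ whose image in $\pi_*(M_i(r)\wedge V_i\wedge F)$ is $\iota\wedge z\wedge\theta$. Let $f$ be its symbol.

Write $K=K(j_0,\dots,j_{i-1},s)$. Since $w\theta=\bv_m^{\,c_0}\bar a$, the image of $\omega(\kappa)$ in $\pi_*\Gamma(S^\rho\wedge K\wedge V_i)$ is $\bv_m^{\,c_0}\bar a\wedge z$. The exponents of $K$ are at least $e_0,\dots,e_i$, so there is a unital map $K\to K(e_0,\dots,e_i)\simeq\M\wedge V_i$. Apply this map and then the multiplication of $V_i$. By Proposition \ref{prop:rings}(b), we conclude that the image of $\omega(\kappa)$ in $\pi_*\Gamma(S^\rho\wedge K(e_0,\dots,e_i))$ is $\bv_m^{\,c_0}\bv_{i+1}^{\,N}\bar a$. Taking symbols gives the congruence for $f$.

Let $\kappa_i(r,N)$ be the image of $\kappa$ in $\pi_*(M_i\wedge F)$. Its degree and symbol are as claimed by (3) of Section \ref{sub:moore}.
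\end{proof}

\section{Counting}\label{sec:count}

In this section, we multiply the classes of Theorem \ref{thm:towers} and prove Theorem \ref{thm:main}. Let
\[
X=V_m\wedge(M_{m+1}\wedge F)\wedge\cdots\wedge(M_{n-1}\wedge F).
\]
There are $k$ factors in parentheses. The spectrum $X$ depends on $h$, but its number of cells does not.

\subsection{Linear independence}

For $\mathbf r=(r_{m+1},\dots,r_{n-1})\in\{1,\dots,h\}^k$, write $s_i=s_i(r_i)$ and $\mu_i=\mu_i(r_i)$, and let $\mu_m=e_{m+1}$. Call a sequence $\mathbf N=(N_{m+1},\dots,N_n)$ of non-negative integers \emph{allowed} for $\mathbf r$ if
\[
\mu_{i-1}\mid N_i\quad(m<i\leq n),\qquad N_i<s_i/2\quad(m<i<n).
\]
For such a sequence, let
\[
\kappa(\mathbf r,\mathbf N)=u_{m+1}^{N_{m+1}/e_{m+1}}\wedge\kappa_{m+1}(r_{m+1},N_{m+2})\wedge\cdots\wedge\kappa_{n-1}(r_{n-1},N_n)\in\pi_*X .
\]
Its degree is
\begin{equation}\label{eqn:degree}
t(\mathbf r,\mathbf N)=k+\sum_{i=m+1}^{n-1}(j_i-s_i+N_i)|v_i|+N_n|v_n| .
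\end{equation}

\begin{prop}\label{prop:indep}
The rank of $\pi_tX$ is at least the number of pairs $(\mathbf r,\mathbf N)$, with $\mathbf N$ allowed for $\mathbf r$, such that $t(\mathbf r,\mathbf N)=t$.
\end{prop}
\begin{proof}
Let $K=K(j_0,\dots,j_{n-1})$. Apply the construction $\omega$ to each of the $k$ factors $M_i\wedge F$, map the results and $\M\wedge V_m$ to $K$, and multiply. This defines a homomorphism $\pi_*X\to\pi_*\Gamma(S^{k\rho}\wedge K)$. It takes $\kappa(\mathbf r,\mathbf N)$ to the product of $\bv_{m+1}^{\,N_{m+1}}$ with $k$ classes of odd degree. By Lemma \ref{lem:detect} and Theorem \ref{thm:towers}, the subgroup of $\pi_*X$ generated by these classes maps to the $\F_2$-vector space $H$, and $\kappa(\mathbf r,\mathbf N)$ goes to
\begin{equation}\label{eqn:product}
v_{m+1}^{N_{m+1}}\prod_{i=m+1}^{n-1}v_i^{j_i-s_i}\bigl(v_m^{c_0}v_{i+1}^{N_{i+1}}+g_i\bigr),\qquad g_i\in(v_{m+1},\dots,v_i).
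\end{equation}
Here, we have used that $v_0,\dots,v_{m-1}$ and $v_m^{e_m}$ are zero in $H$. It suffices to show that the elements (\ref{eqn:product}) are linearly independent.

Order the monomials of $H$ lexicographically by their exponents of $v_{m+1},\dots,v_{n-1}$, the exponent of $v_{m+1}$ being the most significant. In the $i$-th factor, every monomial of $g_i$ is strictly greater than $v_m^{c_0}v_{i+1}^{N_{i+1}}$. So (\ref{eqn:product}) is the sum of
\[
v_m^{kc_0}\,v_n^{N_n}\prod_{i=m+1}^{n-1}v_i^{j_i-s_i+N_i}
\]
and of strictly greater monomials. This monomial is non-zero by (\ref{eqn:em}) and because $N_i<s_i$. Further, $s_i/2<s_i-N_i\leq s_i$ and $s_i(r+1)=2s_i(r)$. So the exponent of $v_i$ determines both $r_i$ and $N_i$, and different pairs $(\mathbf r,\mathbf N)$ have different leading monomials.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
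Let $T$ be large and let $h=\lfloor\gamma^{-1}\log_2T\rfloor$, so that $j_{n-1}\leq T$. Fix $\mathbf r$. By (\ref{eqn:mu}), the number of allowed sequences $\mathbf N$ with $N_n<T$ is at least
\[
\frac{T}{\mu_{n-1}}\prod_{i=m+1}^{n-1}\frac{s_i}{2\mu_{i-1}}
=\frac{T}{\mu_m}\prod_{i=m+1}^{n-1}\frac{s_i}{2\mu_i}\geq c_1T
\]
for a constant $c_1>0$. By (\ref{eqn:degree}), their degrees lie between $0$ and $C_1T$ for a constant $C_1$.

These degrees are distinct. Indeed, for $m<i<n$, the integer $N_{i+1}$ is a multiple of $\mu_i\geq2ns_i$, whereas
\[
\sum_{l=m+1}^{i}N_l|v_l|<ns_i|v_{i+1}|
\]
because $s_{m+1}\leq\cdots\leq s_i$. So the degree determines $N_n,N_{n-1},\dots,N_{m+1}$ in turn.

Let $b(t)$ be the number of pairs $(\mathbf r,\mathbf N)$ of degree $t$ with $N_n<T$. There are $h^k$ choices for $\mathbf r$, so we have shown that
\[
b(t)\leq h^k,\qquad\sum_{0\leq t\leq C_1T}b(t)\geq c_1Th^k .
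\]
It follows that there is a constant $c_2>0$ such that $b(t)\geq c_2h^k$ for at least $c_2T$ values of $t\leq C_1T$. By Proposition \ref{prop:indep}, $\rk\pi_tX\geq c_2h^k$ for these $t$.

The number $C_2$ of cells of $X$ is a constant, and the dimensions of the cells are bounded in absolute value by a constant multiple of $T$. The cellular filtration gives
\[
\rk\pi_tX\leq\sum_{\text{cells } e}\rk\pi_{t-\dim e}S .
\]
So, for each of the above values of $t$, there is a cell $e$ with $\rk\pi_{t-\dim e}S\geq c_2h^k/C_2$. A given stem arises in this way from at most $C_2$ values of $t$. Therefore, at least $c_2T/C_2$ stems, all bounded by a constant multiple of $T$, have rank at least $c_2h^k/C_2$.

Rescaling $T$, we obtain a constant $c>0$ such that, for all large $T$, at least $cT$ of the stems $t\leq T$ have rank at least $c(\log T)^k$. Since $k$ was arbitrary, applying this with $k+1$ in place of $k$ proves the theorem.
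\end{proof}

\end{document}
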